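\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\swapnumbers
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\theoremstyle{definition}
\newtheorem{Num}[Thm]{}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\FF}{\mathbb F}
\newcommand{\eps}{\varepsilon}
\renewcommand{\phi}{\varphi}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\rk}{\operatorname{rk}}
\begin{document}

\title{\bf On the uniqueness of product decompositions\\ up to quasi-isometry}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove a Krull--Remak--Schmidt theorem for quasi-isometries that needs no
curvature hypothesis. It applies to finitely generated groups whose asymptotic
cones have finite rank and which are centerless in a large scale sense. Such
groups factor uniquely into indecomposable spaces, and quasi-isometries between
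their products preserve the factors, modulo a free abelian factor. In particular
we classify the products of lamplighter groups with $\ZZ^k$ up to quasi-isometry,
which solves a problem of Dumoncel. The main step is a bi-Lipschitz de Rham theorem
for metric spaces in which the top dimensional cycles branch everywhere.
\end{abstract}

A metric space is \emph{indecomposable} if it is unbounded and not quasi-isometric
to a product of two unbounded spaces. We study when a group factors uniquely into
indecomposable spaces, and when quasi-isometries preserve the factors. Some
hypotheses are needed. Grigorchuk's group is quasi-isometric to its square, and a
central element of infinite order allows one to shear a product.

We use two conditions. The \emph{rank} of a metric space is the supremum of the $k$
for which it contains a Lipschitz image of a $k$-simplex of positive Hausdorff
$k$-measure. The asymptotic cones of a group have finite rank if they are finite
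dimensional, and thus whenever the group has finite Assouad--Nagata dimension
\cite{DH}. A space which is bi-Lipschitz to a geodesic space of finite rank $n$ is
\emph{branching} if each point is isolated in the intersection of the supports of
finitely many Lipschitz $n$-chains; see \ref{Supports} and \ref{Branching}. A space
has \emph{no drift} if one cannot get arbitrarily far from its identity map by
bounded steps through quasi-isometries with fixed constants; see \ref{Drift}.
We call a space \emph{admissible} if it is quasi-isometric to a geodesic space,
has no drift, and all its asymptotic cones are branching.

\medskip\noindent\textbf{Theorem A}
{\em The class of admissible spaces is closed under quasi-isometries, finite products
and passing to direct factors. Every admissible space is quasi-isometric to a
finite product of indecomposable ones. Suppose that
\[
\Phi:X_1\times\cdots\times X_m\times\ZZ^k\longrightarrow
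Y_1\times\cdots\times Y_n\times\ZZ^l
\]
is a quasi-isometry, where the $X_i$ and $Y_j$ are admissible and indecomposable.
Then $m=n$ and $k=l$. After renumbering, there are quasi-isometries
$f_i:X_i\to Y_i$ such that the $Y_i$-coordinate of $\Phi(x_1,\dots,x_m,v)$ is at
uniformly bounded distance from $f_i(x_i)$.}

\medskip\noindent
Cancellation and uniqueness of roots follow by counting factors. Let $X$ and $Z$ be
admissible and let $Y$ be any metric space. If $X\times Z$ is quasi-isometric to
$Y\times Z$, or $X^r$ to $Y^r$ for some $r\geq1$, then $X$ is quasi-isometric to $Y$.

For a finitely generated group $G$ we consider the following properties. Both fail
if $G$ has a central element of infinite order.
\begin{enumerate}
\item[(Z1)] In every asymptotic cone of $G$, the stabilizer of the base point $o$
in the ultrapower of $G$ has no totally bounded orbit other than $\{o\}$.
\item[(Z2)] Every quasi-isometry $f:G\to G$ with $d(g,f(g))=o(|g|)$ has finite
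distance from the identity.
\end{enumerate}

\noindent\textbf{Theorem B}
{\em Let $G$ be a finitely generated group whose asymptotic cones have finite rank
and which satisfies (Z1). If $G$ satisfies (Z2) or is semihyperbolic, then $G$ is
admissible. The following groups are admissible.
\begin{enumerate}
\item[(a)] The lamplighter groups $F\wr\ZZ$ with $F$ finite and nontrivial, the groups
$BS(1,n)$ with $n\geq2$, and the lattices in $\mathrm{Sol}$.
\item[(b)] All lattices in centerless simple Lie groups of real rank at least $2$.
\item[(c)] The finitely generated acylindrically hyperbolic groups whose asymptotic
cones have finite rank.
\end{enumerate}}

\noindent
Dumoncel \cite[Sec.~7]{Du1}, \cite[Sec.~3.7]{Du2} records the quasi-isometric
classification of the groups $(F\wr\ZZ)\times\ZZ$ as an open problem. We obtain the
answer, for any number of factors.

\medskip\noindent\textbf{Corollary}
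{\em Let $F_i,F_j'$ be nontrivial finite groups. The groups
$\ZZ^k\times\prod_{i=1}^m(F_i\wr\ZZ)$ and $\ZZ^l\times\prod_{j=1}^n(F'_j\wr\ZZ)$ are
quasi-isometric if and only if $k=l$, $m=n$ and, after renumbering, $|F_i|$ and
$|F_i'|$ are powers of a common integer for each $i$.}

\medskip\noindent
Theorem A rests on the following result. Here a metric space is \emph{irreducible}
if it has more than one point and is not bi-Lipschitz to a product of two spaces
with more than one point each.

\medskip\noindent\textbf{Theorem C}
{\em Every branching space is bi-Lipschitz to a product $W=W_1\times\cdots\times W_m$
of irreducible spaces. For every bi-Lipschitz homeomorphism $h:W\to Y_1\times Y_2$
there is a set $I\subseteq\{1,\dots,m\}$ such that $h$ is the product of bi-Lipschitz
homeomorphisms $\prod_{i\in I}W_i\to Y_1$ and $\prod_{i\notin I}W_i\to Y_2$.}

\medskip\medskip
The closest earlier result is the splitting theorem of Kapovich, Kleiner and Leeb
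\cite{KKL}, which extends work of Kleiner and Leeb \cite{KL}. It gives the last
assertion of Theorem A for factors whose cones are of one of two types: they branch
along trees of cut points, or they are thick irreducible euclidean buildings. This
accounts for (c) and for the uniform lattices in (b), but not for the groups in (a)
or the nonuniform lattices. The first type carries no bound on the rank, so our
theorem does not contain theirs. Peng \cite{Peng} describes the quasi-isometries of
a class of solvable Lie groups that includes the powers of $\mathrm{Sol}$.
For \emph{isometric} decompositions of metric spaces, see Foertsch--Lytchak
\cite{FL} and Lytchak \cite{Lyt}.

Supports of local homology classes are a basic tool in \cite{KL,KKL}. The lattice
generated by their germs is used by Kramer \cite[Secs.~4--6]{Kr} to recover the local
structure of a euclidean building, and Section~2 studies a Lipschitz version of this
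lattice. Comparing two decompositions by exchanging coordinates is a device from
Chang--J\'onsson--Tarski \cite{CJT}. The absence of drift plays the role that
nontranslatability has in \cite{KKL}.

\medskip\noindent\textbf{Outline of the paper.}\\
Section~1 introduces supports and shows that certain deformations preserve them.
In Section~2 we compute the lattice of their germs in a product. Section~3 compares
two product decompositions along suitable continua. Theorems C, A and B are proved
in Sections 4, 5 and 6. The Appendix lists the facts from dimension theory that we use.

Products carry the sum metric. Two maps are \emph{$r$-near} if their distance is at most
$r$ at every point. Coefficients are in the field $\FF$ with two elements,
cohomology is \v Cech cohomology, and $\dim$ is the cohomological dimension over
$\FF$. A \emph{continuum} is a nonempty compact connected metric space.

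\section{Supports of Lipschitz chains}

\begin{Num}\textbf{The rank.}\label{Rank}\\
We write $\rk X$ for the rank of $X$. By \ref{Dim}, the image of a Lipschitz
$k$-simplex in $X$ has dimension at most $k$, and at most $k-1$ if $k>\rk X$.

Let $\sigma:\Delta^k\to X$ be Lipschitz. Kirchheim \cite{Ki} proves that for almost
every $u$ there is a seminorm $\|\cdot\|_u$ on $\RR^k$ with
\[
d(\sigma(v),\sigma(w))=\|v-w\|_u+o(|v-u|+|w-u|).
\]
By his area formula, the image of $\sigma$ has positive $k$-measure if and only if
$\|\cdot\|_u$ is a norm on a set of positive measure. We apply this and Fubini's
Theorem to the restrictions of $\sigma$ to translates of coordinate subspaces.
It follows that $\rk X$ is the supremum of the numbers which occur, for some $k$ and
$\sigma$, as the codimension of the kernel of $\|\cdot\|_u$ on a set of positive
measure. Hence
\[
\rk(X_1\times X_2)=\rk X_1+\rk X_2.
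\]
Suppose that $\|\cdot\|_u$ is a norm. The restriction $\tau$ of $\sigma$ to a small
simplex around $u$, rescaled to $\Delta^k$, has arbitrarily small fibers. By
\ref{EpsMap} we can arrange that
\begin{equation}\label{essential}
\tau^*:H^k(\tau(\Delta^k),\tau(\partial\Delta^k))\longrightarrow
H^k(\Delta^k,\partial\Delta^k)\quad\text{is onto.}
\end{equation}
In particular, $\rk X$ is at most the supremum of the dimensions of the compact
subsets of $X$.
\end{Num}

\begin{Num}\textbf{Supports.}\label{Supports}\\
Assume that $\rk X=n<\infty$. A \emph{chain} is a finite sum of Lipschitz singular
simplices, and $|c|$ is the union of the images of the simplices occurring in $c$.
Note that $\dim|c|\leq n$ for chains of degree at most $n+1$.

Let $c$ be an $n$-chain and let $K\supseteq|c|$ be compact, with $\dim K\leq n$. If
$U\subseteq K-|\partial c|$ is open in $K$, then $c$ is a singular cycle of the pair
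$(K,K-U)$. So it defines a linear form $c_U$ on $H^n_c(U)=H^n(K,K-U)$. The
\emph{support} $S=\supp c$ consists of the points $x\in K-|\partial c|$ with
$c_U\neq0$ for all such $U$ containing $x$. It lies in $|c|$ and is closed in
$X-|\partial c|$. It does not depend on $K$, because
$H^n_c(U)\to H^n_c(U\cap|c|)$ is onto.

By \ref{Dim}(3) we have $c_U=0$ if $U$ misses $S$. Together with \eqref{essential},
this shows that some $n$-chain has nonempty support. It also shows that $c_U$
factors through $H^n_c(U\cap S)$ for every $U$. Therefore
\begin{equation}\label{nonzero}
H^n_c(V)\longrightarrow H^n_c(W)\quad\text{is nonzero for all nonempty open subsets }
V\subseteq W\text{ of }S.
\end{equation}
In particular $S$ has local dimension $\dim_xS=n$ at each of its points.
\end{Num}

\begin{Lem}[The Sliding Lemma]\label{Sliding}
Let $x\in S=\supp c$ and assume that the closed ball $\bar B_\rho(x)$ misses
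$|\partial c|$. Let $H:X\times[0,1]\to X$ be a Lipschitz homotopy with $H_0=\mathrm{id}$,
such that each $H_t$ is $\rho/4$-near to the identity. If $H_1$ is injective on every
pure $n$-dimensional continuum in $S\cap\bar B_\rho(x)$, then $H_1(x)\in S$.
\end{Lem}
\begin{proof}
Put $M=S\cap\bar B_\rho(x)$ and $E=M-B_\rho(x)$, and let $0<\eta<\rho/2$. By
\eqref{nonzero} there is a nonzero class $\alpha\in H^n(M,E)$ which comes from
$H^n_c(S\cap B_\eta(x))$. By the continuity of \v Cech cohomology and Zorn's Lemma,
there is a minimal closed set $N\subseteq M$ such that the restriction
$\alpha_N\in H^n(N,N\cap E)$ is nonzero. This set contains a point $x'\in B_\eta(x)$.
Minimality implies that $N$ is connected, that $N-E$ is dense in $N$, and that
$\alpha_N$ comes from $H^n_c(O)$ for every nonempty open $O\subseteq N-E$. So $N$ is a
pure $n$-dimensional continuum, and $H_1$ embeds it.

Put $K=H(N\times[0,1])$ and $K_0=H((N\cap E)\times[0,1])$. Finitely many Lipschitz
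$(n+1)$-simplices cover $K$, whence $\dim K\leq n$. Also $H_1(x')\notin K_0$.
Suppose that $H_1(x')\notin N$. Then $U=K-(N\cup K_0)$ contains $H_1(x')$, and
$O=N\cap H_1^{-1}(U)$ is a nonempty open subset of $N-E$. The map $H_1$ embeds $O$ as
a closed subset of $U$, so $H^n_c(U)\to H^n_c(O)$ is onto. We obtain a class
$\gamma\in H^n(K,K_0)$ which comes from $H^n_c(U)$ and satisfies
$H_1^*\gamma=\alpha_N$. But $H_0^*\gamma=0$, since $U$ misses $N$. This is impossible,
because $H_0$ and $H_1$ are homotopic as maps $(N,N\cap E)\to(K,K_0)$.

Thus $H_1(x')\in M$. As $\eta$ is arbitrary and $M$ is compact, $H_1(x)\in M$.
\end{proof}

\section{Singular germs in products}

All spaces in this section have finite rank. The degree of a chain whose support we
take is always the rank of the ambient space.

\begin{Num}\textbf{Singular germs.}\\
Let $x\in X$ and $n=\rk X$. We denote by $V_x$ the vector space of $n$-chains $c$ with
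$x\notin|\partial c|$, modulo those with $x\notin\supp c$. Two chains which agree in
$V_x$ agree in $V_y$ for all $y$ near $x$. So each element of $V_x$ has a support germ
at $x$.

A set is \emph{singular at $x$} if its germ at $x$ is obtained from the support germs
of finitely many nonzero elements of $V_x$ by unions and intersections. Such a germ
contains $x$, is closed and locally compact, and has dimension at most $n$. A set which
is singular at $x$ is singular at all of its points near $x$. These notions are
invariant under bi-Lipschitz homeomorphisms.
\end{Num}

\begin{Lem}\label{Kunneth}
For $x=(x_1,x_2)\in X=X_1\times X_2$, the cross product induces an isomorphism
$V_{x_1}\otimes V_{x_2}\to V_x$.
\end{Lem}
\begin{proof}
Put $n_i=\rk X_i$ and $n=n_1+n_2$. Given finitely many $n_i$-chains in $X_i$, let
$K_i$ be the union of their images. For open sets $U_i\subseteq K_i$ we have
$H^n_c(U_1\times U_2)=H^{n_1}_c(U_1)\otimes H^{n_2}_c(U_2)$, and a cross product of
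chains defines the tensor product of the linear forms. So the map is well defined.
Chains which are linearly independent in $V_{x_i}$ define independent forms for every
small neighborhood $U_i$ of $x_i$. So the map is injective.

Let $H^L_*$ be the homology of Lipschitz chains. As $(n+1)$-chains have images of
dimension at most $n$, the space $V_x$ is a quotient of $H^L_n(X,X-x)$. The Lipschitz
simplices of $X$ form a simplicial set, which is the product of those of $X_1$ and
$X_2$, and barycentric subdivision preserves Lipschitz chains. Hence the
Eilenberg--Zilber Theorem and excision give, as for singular homology,
\[
H^L_*(X,X-x)=H^L_*(X_1,X_1-x_1)\otimes H^L_*(X_2,X_2-x_2).
\]
If chains $u,v$ have degrees $(p,q)\neq(n_1,n_2)$ with $p+q=n$, then
$\dim(|u|\times|v|)<n$ by \ref{Rank}. Such products vanish in $V_x$, and
surjectivity follows.
\end{proof}

\begin{Prop}\label{Product}
The singular germs at $(x_1,x_2)\in X_1\times X_2$ are precisely the finite unions of
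products $B\times C$, with $B$ singular at $x_1$ and $C$ singular at $x_2$.
\end{Prop}
\begin{proof}
By \ref{Kunneth}, applied at nearby points, the germ of $\supp(u\times v)$ is that of
$\supp u\times\supp v$. Taking intersections and unions, we see that all the sets in
the statement are singular. They form a lattice, so it remains to show that the
support germ of each nonzero $w\in V_x$ is among them.

Choose finite dimensional subspaces $E_i\subseteq V_{x_i}$ with $w\in E_1\otimes E_2$.
They are finite sets. For $y_i$ near $x_i$ we have linear maps $E_i\to V_{y_i}$, with
kernels $N(y_i)$. By \ref{Kunneth}, a point $(y_1,y_2)$ near $x$ is in $\supp w$ if and
only if $w\notin N(y_1)\otimes E_2+E_1\otimes N(y_2)$. For a proper subspace
$A\subseteq E_i$, the germ
\[
S_i(A)=\{y_i\mid N(y_i)\subseteq A\}=\bigcap_{u\in E_i-A}\supp u
\]
is singular. The germ of $\supp w$ is the union of the sets $S_1(A_1)\times S_2(A_2)$,
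taken over the finitely many pairs with $w\notin A_1\otimes E_2+E_1\otimes A_2$.
\end{proof}

\begin{Num}\textbf{Branching spaces and splittings.}\label{Branching}\\
A space is \emph{branching} if it is bi-Lipschitz to a geodesic space, has finite rank,
and $\{x\}$ is singular at $x$ for every point $x$. A one-point space is branching, and
every other branching space has positive rank. By \ref{Product}, a product is branching
if and only if both factors are.

A \emph{splitting} $X=X_1\times X_2$ is a bi-Lipschitz homeomorphism of $X$ onto a
product. Its \emph{slices} through $p=(p_1,p_2)$ are $X_1(p)=X_1\times\{p_2\}$ and
$X_2(p)=\{p_1\}\times X_2$. For branching $X$, Proposition~\ref{Product} has two
consequences.
\begin{enumerate}
\item[(1)] A set $B\subseteq X_1$ is singular at $p_1$ if and only if $B\times\{p_2\}$ is
singular at $p$.
\item[(2)] Let $S$ be singular at $p$. Write $S\cap X_1(p)=B\times\{p_2\}$ and
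$S\cap X_2(p)=\{p_1\}\times C$. Then $B$ and $C$ are singular at $p_1$ and $p_2$, and
$S\subseteq B\times C$ near $p$.
\end{enumerate}
\end{Num}

\section{Tight continua}

All spaces in this section are branching. A \emph{leaf} of $X$ is an intersection of
finitely many slices, which may belong to different splittings.

\begin{Lem}\label{Leaf}
Let $L$ be a leaf of $X$, let $X=Y_1\times Y_2$ be a splitting and let
$p=(p_1,p_2)\in L$. Suppose that $B\subseteq Y_1$ and $C\subseteq Y_2$ are singular at
$p_1$ and $p_2$, and that $L$ contains $B\times\{p_2\}$ and $\{p_1\}\times C$. Then
$B\times C\subseteq L$ near $p$. Every singular germ at $p$ which lies in $L$ is
contained in such a product.
\end{Lem}
\begin{proof}
We may assume that $L=X_1(p)$ for a splitting $X=X_1\times X_2$. The set
$T=(B\times C)\cap X_2(p)$ is singular at $p$. It meets $Y_1(p)$ and $Y_2(p)$ only in
$p$, because $L\cap X_2(p)=\{p\}$. By \ref{Branching}(2) for $Y_1\times Y_2$, the germ
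of $T$ is $\{p\}$. By \ref{Branching}(2) for $X_1\times X_2$, the germ of $B\times C$
lies in $X_1(p)$. The last claim follows from \ref{Branching}(2).
\end{proof}

\begin{Num}\textbf{Tightness.}\label{Tight}\\
A continuum $A\subseteq Z$ is \emph{tight} if the following holds. For every branching
space $P$, every $p\in P$ and every splitting
$(\phi_1,\phi_2):Z\times P\to Y_1\times Y_2$ we have
\[
\dim\phi_1(A\times\{p\})+\dim\phi_2(A\times\{p\})=\dim A.
\]
Bi-Lipschitz homeomorphisms of $Z$ preserve tightness. For a branching space $Q$ and
$q\in Q$, the set $A$ is tight in $Z$ if and only if $A\times\{q\}$ is tight in
$Z\times Q$. For the `if' part, absorb $Q$ into $Y_2$. In particular, all parallel
copies of a tight continuum in a slice are tight.
\end{Num}

\begin{Lem}[The Transport Lemma]\label{Transport}
In this situation, let $A$ be tight. If $\phi_j$ is constant on $A\times\{p\}$ for one
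$p\in P$, then this holds for every $p\in P$.
\end{Lem}
\begin{proof}
Say $j=2$. The set of such $p$ is closed. If $p$ belongs to it, then $\phi_1(\cdot,p)$ is
injective on $A$. For $p'$ close to $p$, the fibers of $\phi_1(\cdot,p')$ on $A$ are
therefore small, and $\dim\phi_1(A\times\{p'\})\geq\dim A$ by \ref{EpsMap}. The
continuum $\phi_2(A\times\{p'\})$ then has dimension $0$ and is a point. So the set is
also open, and $P$ is connected.
\end{proof}

\begin{Lem}\label{Full}
Let $A$ be a pure $d$-dimensional continuum in a leaf $L$ of $Z$. Suppose that at each
point of $A$, the germ of $A$ is contained in a singular germ lying in $L$, and that
all singular germs lying in $L$ at this point have dimension at most $d$. Then $A$ is
tight.
\end{Lem}
\begin{proof}
By \ref{Branching}(1), the hypotheses pass to $A\times\{p\}$ and the leaf
$L\times\{p\}$ of $Z\times P$. So it suffices to consider a splitting
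$(\phi_1,\phi_2)$ of $Z$ itself. Let $a\in A$. By \ref{Leaf}, the germ of $A$ at $a$ is
contained in a singular germ $B\times C\subseteq L$. The dimensions $e_1,e_2$ of the
germs $B,C$ satisfy $e_1+e_2\leq d$. Let $A_0$ be a compact subset of a sufficiently
small neighborhood of $a$ in $A$, with nonempty interior in $A$. Then
\[
d=\dim A_0\leq\dim\phi_1(A_0)+\dim\phi_2(A_0)\leq e_1+e_2\leq d,
\]
whence $\dim\phi_j(A_0)=e_j$. As $A_0$ need not contain $a$, this shows that $(e_1,e_2)$
is a locally constant function of $a$. So it is constant. Covering $A$ by finitely many
sets $A_0$, we get $\dim\phi_j(A)=e_j$.
\end{proof}

Now we fix two splittings
\[
(\pi_1,\pi_2):X\to X_1\times X_2\quad\text{and}\quad(\phi_1,\phi_2):X\to Y_1\times Y_2.
\]
We write $(x,a)$ for the point with coordinates $x\in X_1$ and $a\in X_2$. For
$p,q\in X$, let $p*q$ be the point with $\phi_1(p*q)=\phi_1(p)$ and
$\phi_2(p*q)=\phi_2(q)$. For $a,b\in X_2$ we put
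\[
\theta_{a,b}:X_1\to X_1,\qquad\theta_{a,b}(x)=\pi_1\big((x,a)*(x,b)\big).
\]
This is Lipschitz in $(x,a,b)$, and $\theta_{a,a}$ is the identity.

\begin{Prop}\label{Injective}
Let $n=\rk X_1$, let $S\subseteq X_1$ be the support of an $n$-chain, and let $x\in S$.
There is a $\rho>0$ such that all the maps $\theta_{a,b}$ are injective on every pure
$n$-dimensional continuum $N\subseteq S\cap\bar B_\rho(x)$.
\end{Prop}
\begin{proof}
Fix $a_0\in X_2$ and put $p=(x,a_0)$. By \ref{Leaf} there are compact sets
$B\subseteq Y_1$ and $C\subseteq Y_2$, singular at $\phi_1(p)$ and $\phi_2(p)$, such that
$B\times C$ lies in $X_1(p)$ and contains $S\times\{a_0\}$ near $p$. Shrinking them, we
may assume that their dimensions $d_1,d_2$ are those of their germs. Singular germs in
$X_1(p)$ have dimension at most $n$, so $d_1+d_2=n$. We choose $\rho$ so small that
$(S\cap\bar B_\rho(x))\times\{a_0\}$ projects to points of $B$ and $C$ at which these
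sets are singular.

Given $N$, put $A_j=\phi_j(N\times\{a_0\})$. If $A_0$ is a compact neighborhood of a
point in $A_1$, then $A_0\times A_2$ contains a nonempty open subset of
$N\times\{a_0\}$. Thus $\dim A_0+d_2\geq n$. So $A_1$ is a pure $d_1$-dimensional
continuum, and likewise $A_2$ is pure of dimension $d_2$.

\medskip
{\em Claim 1. The continua $A_1$ and $A_2$ are tight.}

\smallskip\noindent
Let $q$ be a point with $Y$-coordinates $(u,v)\in A_1\times A_2$. The leaf
$L=X_1(p)\cap Y_1(q)$ contains $B\times\{v\}$, which is singular at $q$ and contains
$A_1\times\{v\}$. Let $B'\times\{v\}$ be any singular germ at $q$ lying in $L$. By
\ref{Leaf}, the singular germ $B'\times C$ at $q$ lies in $X_1(p)$. Since
$\dim_vC\geq\dim_vA_2=d_2$, we get $\dim_uB'\leq d_1$. Now \ref{Full} applies to
$A_1\times\{v\}$. The argument for $A_2$ is the same.

\medskip
Let $\xi(u,v)\in X_1$ be the $X_1$-coordinate of $(u,v)\in A_1\times A_2$. Then $\xi$ is
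injective, and its image contains $N$.

\medskip
{\em Claim 2. For each $a\in X_2$ there are embeddings $\mu_a:A_1\to Y_1$ and
$\nu_a:A_2\to Y_2$ with tight images, such that $(\xi(u,v),a)$ has the $Y$-coordinates
$(\mu_a(u),\nu_a(v))$.}

\smallskip\noindent
By Claim 1 and \ref{Tight}, each row $R=\xi(A_1\times\{v\})$ is tight in $X_1$. The map
$\phi_2$ is constant on $R\times\{a_0\}$, and hence on $R\times\{a\}$ by \ref{Transport}.
Similarly, $\phi_1(\xi(u,v),a)$ does not depend on $v$. This defines $\mu_a$ and $\nu_a$,
and they are injective because $\xi$ is. The tight set $R\times\{a\}$ equals
$\mu_a(A_1)\times\{\nu_a(v)\}$, so $\mu_a(A_1)$ is tight. The same holds for $\nu_a(A_2)$.

\medskip
The map $\pi_2$ is constant on $\mu_a(A_1)\times\{\nu_a(v)\}$. By \ref{Transport}, it is
constant on $\mu_a(A_1)\times\{y\}$ for every $y\in Y_2$. In the same way it is constant
on $\{y\}\times\nu_b(A_2)$ for every $y\in Y_1$. So $\pi_2$ is constant on
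$\mu_a(A_1)\times\nu_b(A_2)$, and $\pi_1$ is injective on this set. Since
$\theta_{a,b}(\xi(u,v))=\pi_1(\mu_a(u),\nu_b(v))$, the proposition follows.
\end{proof}

\section{Splittings of branching spaces}

We keep the two splittings of the branching space $X$.

\begin{Thm}\label{Box}
Every slice $\Sigma$ of $X_1\times X_2$ is closed under the operation $*$. In other words,
$\Sigma=\phi_1(\Sigma)\times\phi_2(\Sigma)$.
\end{Thm}
\begin{proof}
By symmetry we may take $\Sigma=\{x\}\times X_2$. There are chains $c_1,\dots,c_k$ in $X_1$
whose supports have only the point $x$ in common within a ball $\bar B_\rho(x)$. We choose
$\rho$ so small that this ball misses each $|\partial c_i|$ and that \ref{Injective}
applies to each support. Let $a_0\in X_2$ and let $a,b$ be close to $a_0$. We join $a_0$ to
$a$ and $b$ by short Lipschitz paths $a(t)$ and $b(t)$. The Sliding Lemma applies to
$H_t=\theta_{a(t),b(t)}$ and shows that $\theta_{a,b}(x)$ is in all the supports. So
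$\theta_{a,b}(x)=x$. We have proved:
\begin{enumerate}
\item[($*$)] Each point of $\Sigma$ has a neighborhood $U$ in $\Sigma$ with
$U*U\subseteq\Sigma$.
\end{enumerate}
Let $\gamma:[0,1]\to\Sigma$ be a path, extended to $\RR$ by constants, and put
$F(s,t)=\gamma(s)*\gamma(t)$. Consider the numbers $r\geq0$ such that $F(s,t)\in\Sigma$
whenever $0\leq t-s\leq r$. They form a closed interval containing $0$. Let $r$ be in this
interval and let $r\leq t-s\leq r+\delta$. Then
\[
F(s,t)=F(s,s+r)*F(t-r,t).
\]
The two points on the right lie in the compact set $\Sigma\cap F(\RR^2)$, and they are
uniformly close if $\delta$ is small. By ($*$), the interval contains $r+\delta$ for some
$\delta>0$. So it is unbounded, and $\gamma(0)*\gamma(1)\in\Sigma$.
\end{proof}

\begin{proof}[Proof of Theorem C]
The rank is additive, and factors with more than one point have positive rank. So a
decomposition into irreducible spaces exists. Let $h=(\phi_1,\phi_2)$ and write
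$W=W_i\times P$. By \ref{Box} and the irreducibility of $W_i$, exactly one of
$\phi_1,\phi_2$ is constant on a given slice $W_i\times\{p\}$. The two alternatives define
disjoint closed subsets of the connected space $P$. Therefore exactly one of
$\phi_1,\phi_2$ is independent of the $i$-th coordinate. Let $I$ be the set of those $i$
for which this is $\phi_2$.
\end{proof}

\section{Quasi-isometries of products}

The spaces in this section are quasi-isometric to geodesic spaces. So any two points are
joined by a finite sequence with steps of uniformly bounded size. This property passes to
products and to factors. An \emph{$L$-quasi-isometry} has multiplicative and additive
constant $L$ and an $L$-dense image. A \emph{cone} of $X$ is an ultralimit of pointed spaces
$(X,d/\lambda_n,x_n)$, with arbitrary base points $x_n$ and $\lambda_n\to\infty$. By
\ref{Branching}, having branching cones passes to quasi-isometric spaces, products and
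factors.

\begin{Num}\textbf{Drift.}\label{Drift}\\
An \emph{$L$-path} in $X$ is a finite sequence $\mathrm{id}=\theta_0,\dots,\theta_N$ of
$L$-quasi-isometries of $X$ in which consecutive maps are $L$-near. We say that $X$ has
\emph{no drift} if for each $L$ there is a $D$ such that all members of all $L$-paths are
$D$-near to the identity. This is a quasi-isometry invariant. It passes to factors, as one
sees from the maps $\theta_t\times\mathrm{id}$.

The condition is necessary for Theorem A. If $X$ has drift, we can run back and forth
through $L$-paths with growing displacement. This gives a quasi-isometry
$(x,t)\mapsto(\theta_t(x),t)$ of $X\times\ZZ$ which covers no quasi-isometry of $X$.
\end{Num}

\begin{Lem}\label{Uniform}
Let $\mathcal F$ be a family of uniformly coarsely Lipschitz maps $X\to Y$. Suppose that
for every sequence $f_n\in\mathcal F$ and every cone of $X$, the ultralimit of the $f_n$ is
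a bijection onto the cone of $Y$ based at the images of the base points. Then $\mathcal F$
consists of $L$-quasi-isometries, for some $L$.
\end{Lem}
\begin{proof}
If $d(f_n(x_n),f_n(x_n'))<d(x_n,x'_n)/n-n$ for all $n$, then the ultralimit with base points
$x_n$ and scales $d(x_n,x_n')$ is not injective. If $\lambda_n=d(y_n,f_n(X))\to\infty$,
choose $x_n$ with $d(y_n,f_n(x_n))\leq\lambda_n+1$. The ultralimit with base points $x_n$ and
scales $\lambda_n$ is not surjective.
\end{proof}

\begin{Num}\textbf{Induced splittings.}\\
Suppose that $Z$ and $P$ have branching cones. Let $\Phi_n:Z\times P\to Y_1\times Y_2$ be
$L$-quasi-isometries, let $p_n\in P$ and put $h_n=\Phi_n(\cdot,p_n)$. Let $C$ be a cone of
$Z$, with a fixed decomposition into irreducible factors, and let $D$ be the cone of $P$ at
$(p_n)$ with the same scales. The ultralimit of the $\Phi_n$ is a bi-Lipschitz homeomorphism
$C\times D\to E_1\times E_2$, where $E_j$ is a cone of $Y_j$. By Theorem C, it is the
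product of two bijections
\[
C_1\times D_1\to E_1\quad\text{and}\quad C_2\times D_2\to E_2,
\]
where $C=C_1\times C_2$ and $D=D_1\times D_2$ arise by sorting the irreducible factors. We
call $C=C_1\times C_2$ the splitting \emph{induced} by $(h_n)$.
\end{Num}

\begin{Lem}\label{Persist}
For each $n$, let $h_{n,0},\dots,h_{n,N_n}$ be maps of this form, such that consecutive maps
are $L$-near. Then $(h_{n,0})$ and $(h_{n,N_n})$ induce the same splitting of $C$.
\end{Lem}
\begin{proof}
Let $(u_n)$ and $(v_n)$ represent points of $C$ which differ in exactly one irreducible
factor. Let $\delta^j_n(t)$ be the distance between the $Y_j$-coordinates of $h_{n,t}(u_n)$
and $h_{n,t}(v_n)$. For every sequence $(t_n)$, exactly one of the two ultralimits of
$\delta^j_n(t_n)/\lambda_n$ is nonzero, and its index $j$ tells us to which $C_j$ the factor
belongs. Suppose that the indices for $t_n=0$ and $t_n=N_n$ differ. Then
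$\delta^1_n-\delta^2_n$ changes sign for almost all $n$. It changes by at most $4L$ in each
step, so there are $t_n$ for which the two ultralimits are equal. This is a contradiction.
\end{proof}

\begin{Lem}\label{Closed}
The product of two admissible spaces is admissible.
\end{Lem}
\begin{proof}
Consider the members $\theta$ of all $L$-paths in $X_1\times X_2$. By \ref{Persist}, any
ultralimit of such maps induces the same splittings on the cones of $X_1$ and $X_2$ as the
identity. So it is the product of a bijection between cones of $X_1$ and a bijection between
cones of $X_2$. By \ref{Uniform}, the maps $\pi_1\theta(\cdot,a)$, for $a\in X_2$, are uniform
quasi-isometries of $X_1$. Along an $L$-path and for fixed $a$ they form an $L'$-path, where
$L'$ does not depend on $a$ or on the path. So they are uniformly near to the identity. The
same holds in the second coordinate.
\end{proof}

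\begin{Prop}\label{Slice}
Let $Z$ and $P$ be admissible, with $Z$ indecomposable, and let
$\Phi=(\phi_1,\phi_2):Z\times P\to Y_1\times Y_2$ be a quasi-isometry. Then for one index
$j$, the sets $\phi_j(Z\times\{p\})$, $p\in P$, have uniformly bounded diameter.
\end{Prop}
\begin{proof}
Let $\Psi=(\psi_Z,\psi_P)$ be a quasi-inverse of $\Phi$. For $z,z'\in Z$ we put
\[
\theta_{z,z'}:P\to P,\qquad\theta_{z,z'}(p)=\psi_P(\phi_1(z,p),\phi_2(z',p)).
\]

{\em Claim 1. The maps $\theta_{z,z'}$ are uniform quasi-isometries.}

\smallskip\noindent
We use \ref{Uniform}. Fix scales and sequences $z_n,z_n',p_n$, and let $C,C',D$ be the
cones based at them. The ultralimits of $\Phi$ at $(z_n,p_n)$ and at $(z_n',p_n)$ give
identifications
\[
E_j=C_j\times D_j\quad\text{and}\quad E'_j=C'_j\times D_j
\]
of cones of $Y_j$. The same splitting $D=D_1\times D_2$ occurs in both, as we see from
\ref{Persist} by moving $z_n$ to $z_n'$ in bounded steps. Now consider the ultralimit of
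$\Psi$ on $E_1\times E_2'$. By \ref{Persist}, applied to $\Psi$, it induces the same
splitting on $E_1$ as the ultralimit on $E_1\times E_2$, and the same splitting on $E_2'$ as
the ultralimit on $E_1'\times E_2'$. So it is the product of a bijection from
$C_1\times C_2'$ onto a cone of $Z$ and a bijection from $D_1\times D_2$ onto a cone of $P$.
The latter is the ultralimit of the maps $\theta_{z_n,z_n'}$.

\medskip
{\em Claim 2. There is an $R$ such that for all $z,z',p$ there is a $z''\in Z$ with
$\Phi(z'',p)$ at distance at most $R$ from $(\phi_1(z,p),\phi_2(z',p))$.}

\smallskip\noindent
The maps $\theta_{z,z}$ are uniformly near to the identity. We move $z'$ away from $z$ in
bounded steps. By Claim 1, every $\theta_{z,z'}$ then lies on an $L$-path, for a fixed $L$.
As $P$ has no drift, all these maps are uniformly near to the identity. We can take
$z''=\psi_Z(\phi_1(z,p),\phi_2(z',p))$.

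\medskip
Fix $p_0\in P$. By Claim 2, the space $Z$ is quasi-isometric to
$\phi_1(Z\times\{p_0\})\times\phi_2(Z\times\{p_0\})$. So one of these sets is bounded, say
the second. Suppose that
\[
\lambda_n=d(\phi_2(z_n,p_n),\phi_2(z_n',p_n))\longrightarrow\infty.
\]
Replacing $z_n'$ by the point $z_n''$ from Claim 2, we may assume that
$d(z_n,z_n')=O(\lambda_n)$. Let $C$ be the cone of $Z$ at $(z_n)$ with scales $\lambda_n$.
The factor $C_2$ is a point in the splitting induced by $\Phi(\cdot,p_0)$, but not in the
splitting induced by the maps $\Phi(\cdot,p_n)$. This contradicts \ref{Persist}.
\end{proof}

\begin{proof}[Proof of Theorem A]
The closure properties have been established. A cone of an unbounded space contains a
nonconstant Lipschitz path. So the number of unbounded factors in a decomposition of an
admissible space is at most the rank of any one of its cones. This gives a decomposition into
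indecomposable spaces.

Put $X=\prod X_i$ and $Y=\prod Y_j$. We first remove the abelian factors. In $\RR^k$, the map
$H^k_c(V)\to H^k_c(W)$ is bijective for open balls $V\subseteq W$. So the only singular germ at
a point is that of $\RR^k$ itself. If $C$ is branching, then by \ref{Product} the smallest
singular germ at $(x,v)\in C\times\RR^k$ is the germ of the fiber $\{x\}\times\RR^k$. Every
ultralimit $C\times\RR^k\to C'\times\RR^l$ of $\Phi$ preserves these germs. Hence $k=l$, the
ultralimit maps fibers onto fibers, and it induces a bijection $C\to C'$.

Let $\Phi_v:X\to Y$ be the $Y$-component of $\Phi(\cdot,v)$. By \ref{Uniform}, the $\Phi_v$ are
uniform quasi-isometries. Let $\Psi_0$ be a quasi-inverse of $\Phi_0$. Moving $v$ away from $0$
in unit steps, we see that every $\Psi_0\Phi_v$ lies on an $L$-path, for a fixed $L$. By
\ref{Closed}, the $\Phi_v$ are uniformly near to $\Phi_0$.

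Now fix $j$ and write $Y=Y_j\times Y'$. We apply \ref{Slice} to $\Phi_0$ and each $X_i$. We
obtain a set $I_j$ such that $\Phi_0$ has finite distance from a product of two maps
$\prod_{i\in I_j}X_i\to Y_j$ and $\prod_{i\notin I_j}X_i\to Y'$. Both are necessarily
quasi-isometries. As $Y_j$ is indecomposable, $I_j$ has one element. The sets $I_j$ are
distinct, since the $Y'$-component is bounded on the slices belonging to $I_j$. They cover
$\{1,\dots,m\}$, since $\Phi_0$ is unbounded on the slices belonging to each $X_i$.
\end{proof}

\section{Admissible groups}

Let $G$ be a finitely generated group and let $C$ be a cone of $G$, with scales $\lambda_n$.
We may take the identity element as the base point $o$. The group $\Gamma$ of sequences
$(g_n)$ with $|g_n|=O(\lambda_n)$ acts transitively on $C$ by isometries. Condition (Z1) refers
to the stabilizer $\Gamma_o$.

We will use the usual diagonal argument in ultrapowers. Consider countably many non-strict
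inequalities on distances between points of $C$ and their translates under finitely many
unknown elements of $\Gamma$, including a bound on how far these elements move $o$. If each
finite subsystem has a solution, then so does the whole system.

\begin{Prop}\label{Z1}
If $G$ satisfies (Z1), then every cone of $G$ of finite rank is branching.
\end{Prop}
\begin{proof}
By \ref{Supports} and transitivity, there is a chain $c$ with $o\in\supp c$. Let $s(y)$ be the
infimum of the $r$ such that finitely many $r$-balls cover $\Gamma_oy$. The function $s$ is
$1$-Lipschitz, and positive for $y\neq o$. Let $(y_i)$ be a dense sequence in $|c|-o$.

We use the metric form of Neumann's Lemma due to Conant and Hanson \cite[Lem.~3.1]{CH}. Let a
group act isometrically on a metric space and let $P,Q$ be finite subsets. Suppose that for each
$p\in P$ the orbit of $p$ is not covered by finitely many open $\eps_p$-balls. Then some group
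element $\gamma$ satisfies $d(\gamma p,Q)\geq\eps_p/3$ for all $p\in P$.

By this lemma and the diagonal argument, there is a $\gamma\in\Gamma_o$ with
$d(\gamma y_i,y_j)\geq s(y_i)/6$ for all $i,j$. By continuity, $\gamma|c|\cap|c|=\{o\}$. So the
supports of $c$ and $\gamma c$ meet exactly in $o$. The claim follows by transitivity.
\end{proof}

\begin{Prop}\label{Z2}
If $G$ satisfies (Z2), then $G$ has no drift.
\end{Prop}
\begin{proof}
Otherwise there are $L\geq1$ and $L$-paths $\theta^j_0,\dots,\theta^j_{N_j}$ whose last members
move points $x_j$ by at least $j$. Conjugating by left translations, we can place the $x_j$
anywhere. Put $\eta=1/(2L^2)$ and let $B_j$ be the closed ball of radius $N_j/\eta$ around $x_j$.
We arrange that $d(x_i,x_j)>(N_i+N_j)/\eta$ for $i\neq j$, and that $d(1,B_j)\geq jN_j$. For
$x\in B_j$ let $\theta^x=\theta^j_t$, where $t=\lfloor N_j-\eta d(x,x_j)\rfloor$. For all other
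$x$ let $\theta^x=\mathrm{id}$. Then $\theta^x$ and $\theta^{x'}$ are
$L(\eta d(x,x')+1)$-near. So $f(x)=\theta^x(x)$ is coarsely Lipschitz, and
\[
d(f(x),f(x'))\geq d(x,x')/(2L)-2L.
\]
Given $y\in G$, choose for each $x$ a point $g(x)$ with $d(\theta^x(g(x)),y)\leq L$. Then
$d(g(x),g(x'))\leq d(x,x')/2+4L^2$. Iterating $g$, we find an $x$ with $d(x,g(x))\leq9L^2$, and
$f(x)$ is at uniformly bounded distance from $y$. So $f$ is a quasi-isometry. It moves
$x\in B_j$ by at most $LN_j\leq L|x|/j$, fixes all other points, and moves $x_j$ by at least $j$.
This contradicts (Z2).
\end{proof}

\begin{Lem}\label{Translate}
Suppose that $G$ has drift. For every cone $C$ and every $\eps>0$ there is a bi-Lipschitz
homeomorphism $T$ of $C$ which is $\eps$-near to the identity and moves $o$.
\end{Lem}
\begin{proof}
The maximal displacement changes by at most $L$ in each step of an $L$-path. So for a suitable
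$L$ there are $L$-quasi-isometries whose maximal displacement is within $L$ of $\eps\lambda_n$.
After conjugation by left translations, the maximum is attained at $1$. Let $T$ be their
ultralimit.
\end{proof}

\begin{proof}[Proof of Theorem B]
For the first assertion, it remains by \ref{Z1} and \ref{Z2} to show that a semihyperbolic group
with branching cones has no drift. Such a group has a bounded bicombing by quasi-geodesics
\cite{AB}. Its ultralimit is a $K$-Lipschitz map $\sigma:C\times C\times[0,\infty)\to C$, with
$\sigma(x,y,0)=x$ and $\sigma(x,y,t)=y$ for $t\geq Kd(x,y)$. Choose finitely many chains whose
supports have only $o$ in common within a ball $\bar B_\rho(o)$ that misses their boundaries.
If $G$ has drift, take $T$ as in \ref{Translate}, with $\eps$ small. The Sliding Lemma applies to
$H_t(x)=\sigma(x,T(x),K\eps t)$. It gives $T(o)=o$, a contradiction.

\medskip
(a) These groups are quasi-isometric to horocyclic products of two spaces, each a regular tree
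or a hyperbolic plane. Their cones are $1$-dimensional \cite{Bu,Co} and so have rank $1$. The
groups contain quasi-isometrically embedded branching trees, so each point of a cone is the
center of a bi-Lipschitz tripod. The three arcs joining its ends are $1$-chains whose supports
meet only in the center. Thus the cones are branching.

By Farb--Mosher \cite{FM} and Eskin--Fisher--Whyte \cite{EFW}, every quasi-isometry of one of
these horocyclic products has finite distance from a standard map. Up to a possible flip of the
two factors, a standard map is determined within finite distance by bi-Lipschitz homeomorphisms
of the upper and the lower boundary. It takes each vertical geodesic to within bounded distance
of the vertical geodesic with the corresponding endpoints. Distinct oriented vertical geodesics
diverge linearly in at least one direction. So a standard map with sublinear displacement has no
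flip and trivial boundary maps. This proves (Z2), and \ref{Z2} applies.

\medskip
(b) Let $M$ be the symmetric space and let $m\in M$. The orbit map $G\to M$ is a quasi-isometric
embedding \cite{LMR}. The cones of $M$ are euclidean buildings \cite{KL} and have finite
dimension \cite[Thm.~B]{Kr}. So the cones of $G$ have finite rank.

Let $y=(g_n)\neq o$ and let $\xi\in\partial M$ be the ultralimit of the points $g_nm$. The orbit
$G\xi$ is infinite by Borel's Density Theorem. Its points all have the same type in the building
at infinity, so the Tits angles between distinct ones are at least some $\alpha>0$. If
$h\xi\neq h'\xi$, then comparison at a point of a flat asymptotic to both gives
\[
d(hg_nm,h'g_nm)\geq(2\sin(\alpha/2)-o(1))\,d(m,g_nm)
\]
along the ultrafilter. So already the orbit of $y$ under the constant sequences is not totally
bounded, and (Z1) holds.

Every quasi-isometry of $G$ has finite distance from the restriction of an isometry of $M$ to
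$Gm$; see \cite{KL} for uniform and \cite{Es} for nonuniform lattices. An isometry which moves
$Gm$ sublinearly fixes the limit set $\partial M$ pointwise and is trivial. So (Z2) holds.

\medskip
(c) The group contains two independent loxodromic elements $h_1,h_2$ for an acylindrical action
on a hyperbolic space \cite{Os}, and these are Morse elements \cite{Si}. The ultralimits of
$\langle h_1\rangle$ and $\langle h_2\rangle$ are bi-Lipschitz lines $\ell_1,\ell_2\subseteq C$.
They meet only in $o$, because the two orbits diverge linearly in the hyperbolic space. Each
point of $\ell_i$ separates the two halves of $\ell_i$ in $C$; see \cite[Prop.~3.24]{DMS}.

Let $y\neq o$, choose $i$ with $y\notin\ell_i$, and let $z\in\ell_i$ be nearest to $y$. Put
$\gamma_t=(h_i^{\lfloor t\lambda_n\rfloor})$. For $s\neq t$, a broken geodesic through
$\gamma_sz,\gamma_sy,\gamma_ty,\gamma_tz$ contains the arc of $\ell_i$ between its ends. Its
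first and last segments meet $\ell_i$ only in these ends. So the middle segment meets $\ell_i$,
and $d(\gamma_sy,\gamma_ty)\geq2d(y,\ell_i)$. As $s$ and $t$ can be arbitrarily small, the
diagonal argument gives arbitrarily large $2d(y,\ell_i)$-separated subsets of $\Gamma_oy$. So
(Z1) holds, and the cones are branching.

If a homeomorphism $T$ of $C$ has finite distance from the identity, then $T(\ell_i)$ passes
through $o$, by the separation property. So $T^{-1}(o)\in\ell_1\cap\ell_2=\{o\}$. By
\ref{Translate}, there is no drift.
\end{proof}

\begin{proof}[Proof of the Corollary]
The groups $F\wr\ZZ$ are admissible. They are indecomposable because their cones have rank $1$.
By \cite[II, Thm.~1.2]{EFW}, two of them are quasi-isometric if and only if the orders of the
lamp groups are powers of a common integer. Now apply Theorem A.
\end{proof}

\section{Appendix}

\begin{Num}\textbf{Cohomological dimension.}\label{Dim}\\
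For a compact metric space $K$, the number $\dim K$ is the supremum of the $n$ such that
$H^n_c(U)\neq0$ for some open $U\subseteq K$. The local dimension $\dim_xK$ is the least
dimension of a compact neighborhood of $x$. We call $K$ \emph{pure} if $\dim_xK=\dim K$ for all
$x\in K$. The following facts are standard; see \cite{Dr} and \cite[Ch.~VII]{HW}.
\begin{enumerate}
\item[(1)] The dimension is monotone and additive on products. The dimension of a finite union of
compact sets is the maximum of their dimensions. A continuum of dimension $0$ is a point.
\item[(2)] The covering dimension bounds $\dim K$ from above. If $K$ has Hausdorff $k$-measure
zero, then $\dim K\leq k-1$.
\item[(3)] Let $\dim K\leq n$ and let $U\subseteq K$ be open. Then $H^n_c(U)\to H^n_c(A)$ is onto
for every closed subset $A$ of $U$. If $U$ is the union of open sets $U_i$, then the images of
the groups $H^n_c(U_i)$ generate $H^n_c(U)$.
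\end{enumerate}
Additivity holds because the coefficients form a field. The claims in (3) follow from the exact
sequence of a closed subset and from the Mayer--Vietoris sequence, as the terms of degree $n+1$
vanish.
\end{Num}

\begin{Lem}\label{EpsMap}
Let $(K,A)$ be a compact metric pair and let $\alpha\in H^n(K,A)$. There is an $\eps>0$ such that
$\alpha\in f^*H^n(f(K),f(A))$ for every continuous map $f$ from $K$ to a metric space whose fibers
have diameter less than $\eps$. In particular, if $\dim K$ is finite, then $\dim f(K)\geq\dim K$
whenever the fibers of $f$ are small enough.
\end{Lem}
\begin{proof}
The class $\alpha$ comes from the nerve pair of a finite open covering $\mathfrak U$ of $K$. Let
$\eps$ be a Lebesgue number of $\mathfrak U$. Each fiber of $f$ lies in a member of $\mathfrak U$.
So $f(K)$ has a finite open covering $\mathfrak V$ such that $f^{-1}\mathfrak V$ refines
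$\mathfrak U$. The nerve pair of $f^{-1}\mathfrak V$ on $(K,A)$ is the nerve pair of
$\mathfrak V$ on $(f(K),f(A))$, and the claim follows.
\end{proof}

\end{document}
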